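\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}{Fact}

\def\fg{\mathfrak g}\def\fm{\mathfrak m}\def\fl{\mathfrak l}\def\fr{\mathfrak r}
\def\O{\mathcal O}\def\cH{\mathcal H}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cY{\mathcal Y}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\C{\mathbb C}\def\A{\mathbb A}
\def\End{\operatorname{End}}\def\Aut{\operatorname{Aut}}\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\PGL{\operatorname{PGL}}
\def\SU{\operatorname{SU}}\def\SO{\operatorname{SO}}\def\Lie{\operatorname{Lie}}
\def\Frob{\operatorname{Frob}}\def\Sym{\operatorname{Sym}}\def\tr{\operatorname{tr}}
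\def\ord{\operatorname{ord}}

\title{Construction of unramified towers with given Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field and let $\ell$ be any prime, possibly the characteristic of $k$. We show that a Lie algebra over $\Q_\ell$ belongs to an everywhere unramified $\ell$-adic Lie extension of some function field over $k$, in which a place of degree one splits completely, if and only if it is semisimple.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Galois group of the maximal unramified extension of a number field can be infinite, as Golod and Shafarevich have shown. Each of its open subgroups has finite abelianization, because class numbers are finite. The unramified Fontaine--Mazur conjecture \cite{FM}, \cite{Bo} predicts much more, namely that no quotient of this group is an $\ell$-adic Lie group of positive dimension.

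To ask the same question for a function field one has to exclude extensions of the constants, and one does so by prescribing a split place. Let $k$ be a finite field of characteristic $p$. A curve will always be smooth, projective and geometrically connected. For a curve $C/k$ and a point $x\in C(k)$ we write $\Pi(C,x)$ for the quotient of $\pi_1(C)$ by the closed normal subgroup generated by $\Frob_x$. This is the $k$-rational geometric fundamental group of \cite{FKV}. Its open subgroups have finite abelianization too, and its maximal pro-$\ell$ quotient is the group of the $\ell$-class field tower of the Dedekind ring $\O(C-\{x\})$. Every infinite quotient of $\Pi(C,x)$ gives an asymptotically good tower of curves over $k$.

The analogue of the Fontaine--Mazur conjecture is known to be false for these groups. The first counterexamples were Ihara's Shimura curves \cite{Ih1}, \cite{Ih2}, which live over fields of square order and have Lie algebras of type $A_1$. This leaves the problem of finding the correct statement, that is, of deciding which Lie algebras occur over a given $k$. In this paper we solve it.

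\begin{defn}
A finite dimensional Lie algebra $\fg$ over $\Q_\ell$ occurs over $k$ if there are a curve $C/k$ and a point $x\in C(k)$ such that some quotient of $\Pi(C,x)$ is an $\ell$-adic Lie group with Lie algebra $\fg$.
\end{defn}

\begin{thm}
\label{main}
Let $k$ be any finite field and $\ell$ any prime. A Lie algebra over $\Q_\ell$ occurs over $k$ if and only if it is semisimple.
\end{thm}

\subsubsection*{Comments and Examples:}
The answer does not depend on $k$, and it is the same for $\ell=p$ as for $\ell\neq p$. It concerns the exact $\Q_\ell$-form of $\fg$, so restrictions of scalars and anisotropic forms are included. For instance, there is a curve over $\F_2$ with an \'etale covering whose group is open in $E_8(\Z_2)$ and in which a rational point splits completely. Over prime fields the classical source of asymptotically good towers is the Golod--Shafarevich inequality, see \cite{Be}. The theorem supplies such towers with analytic Galois groups of every possible type, all obtained from torsion points of abelian schemes.

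That the condition is necessary follows quickly from known theorems on weights, so the work lies in the construction. We obtain no bound for the genus. Nor do we decide which compact groups with a given semisimple Lie algebra are quotients of some $\Pi(C,x)$, except that all sufficiently small ones are.

\subsubsection*{The tools of the proof:}
It suffices to treat $k=\F_p$. We look for a family of abelian varieties with multiplication by a CM field $L$, having a member over $\F_p$ whose Frobenius lies in $L$. If $p$ is unramified in $L$, such a member has no deformations. We therefore choose $L$ with a completion $K$ that is totally ramified over $\Q_p$, of large degree. The splitting models of Pappas and Rapoport \cite{PR} then give a smooth projective variety $Y/\F_p$ with monodromy $\SL_2$ and a point of the required kind. All embeddings of $K$ into itself agree on the residue field, and so the one variety $Y$ has many lifts to characteristic $0$. Their unitary groups are indefinite at disjoint sets of real places.

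Abelian varieties whose signatures are disjoint in this sense have a tensor product $A\boxtimes A'$, which is again an abelian variety. Reduction modulo $p$ thus gives tensor powers of a single family, and tensors can be imposed on it in the form of endomorphisms. This method of bounding monodromy in characteristic $p$, starting from a power of a CM abelian variety, is due to B\"ultel \cite{Bu1}, who carries it out with exterior powers at an inert prime. In characteristic $0$ such constructions go back to Satake \cite{Sa}.

We embed $\SL_2$ in a group with Lie algebra $\fg$ and impose just one tensor, the Casimir element of $\fg$. Over $Y$ it is a combination of permutations of tensor factors, and we prove that these are endomorphisms. The locus $Z$ on which the Casimir element is an endomorphism is then non-empty, projective, and stable under Hecke operators. The first property provides the split point, the second makes the covering unramified, and the third forces the monodromy to be all of $\fg$, by an argument of the kind introduced by Chai \cite{Ch}.

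\subsubsection*{Related results:}
After Ihara, further infinite analytic quotients were found by Frey, Kani and V\"olklein \cite{FKV} and by Frey and Kani \cite{FK}. Their groups are projective linear groups, and the ground field is subject to conditions. Holden \cite{Ho} and Achter and Holden \cite{AH} study hypotheses under which an analogue of the Fontaine--Mazur conjecture does hold.

The closest result is \cite{Bu1}: for $p\notin\{2,\ell\}$, every semisimple group over $\Q_\ell$ is the monodromy group of a part of the Tate module of an abelian scheme over a projective curve over $\overline\F_p$. Varieties with Hecke operators of this kind are constructed in \cite{Bu2}. Split places are not discussed in \cite{Bu1}, although its base point would yield one over a large enough finite field. That field cannot be prescribed, because the construction needs a prime over $p$ of large residue degree. I know of no earlier result that treats all semisimple Lie algebras over a given finite field.

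\section{$(\sigma,\tau)$-Structures}
\label{structures}

This section produces a projective variety over $\F_p$ with many lifts to characteristic $0$, and a rational point on it at which Frobenius is trivial. We fix $p$, $\ell$ and a finite extension $E$ of $\Q_\ell$.

\subsection{A CM abelian variety over the prime field}

\begin{defn}
\label{admissible}
Let $K/\Q_p$ be a totally ramified Galois extension of degree $e$. A CM field $L$ with maximal real subfield $F$ is admissible for $(K,E)$ if it is equipped with an element $\alpha\in\O_L$ with $\alpha\bar\alpha=p$ and a prime $\fl|\ell$, such that:
\begin{itemize}
\item[(F.1)] The primes of $L$ over $p$ come in pairs $w\neq\bar w$, and the pairs have a set of representatives $P=P_0\sqcup P_1$ with $P_0,P_1\neq\emptyset$. For $w\in P_0$ one has $\ord_w\alpha=0$. For $w\in P_1$ one has $L_w\cong K$ and $\ord_w\alpha=e/2$.
\item[(F.2)] One has $\fl\neq\bar\fl$ and $L_\fl=E$. If $\ell=p$, then $\fl\in P_0$.
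\end{itemize}
\end{defn}

By Lemma \ref{weil} such data exist with $e$ as large as we please. We fix them, and also an integer $N\geq3$ prime to $p\ell$. A polarization of an abelian scheme with $\O_L$-action is always required to induce complex conjugation on $L$, and to induce isomorphisms on the $p$-divisible and on the $\fl\bar\fl$-divisible group.

Let $A$ be such a polarized abelian scheme over an $\O_K$-scheme $S$. Its de Rham homology $\cH$ is locally free over $\O_L\otimes\O_S$, and it contains the Hodge filtration $\cF$, with $\cH/\cF=\Lie A$. These modules decompose into components $\cH_w$, $\cF_w$, $(\Lie A)_w$ for $w|p$. The polarization pairs $\cH_w$ perfectly with $\cH_{\bar w}$, and $\cF_{\bar w}$ is the annihilator of $\cF_w$. So the theorems of Serre--Tate and Grothendieck--Messing \cite{Me} take the following form.

\begin{fact}
\label{GM}
Along a square-zero thickening of artinian $\O_K$-algebras in which $p$ is nilpotent, the lifts of $A$ with its action and polarization correspond to the $\O_L$-stable lifts of the subbundles $\cF_w\subset\cH_w$, $w\in P$. An endomorphism lifts if and only if it preserves the lifted Hodge filtration.
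\end{fact}

For $w\in P_1$ choose a uniformizer $\varpi$ of $L_w$, and a set $\Phi_w$ consisting of one half of the $e$ embeddings $L_w\to K$. For a set $\Psi$ of such embeddings put
$$Q_\Psi=\prod_{\rho\in\Psi}(\varpi\otimes1-1\otimes\rho(\varpi))\in\O_{L_w}\otimes_{\Z_p}\O_K.$$
Note that $Q_\Psi$ reduces to $\varpi^{|\Psi|}$ over the residue field $\F_p$ of $\O_K$. For $w\in P_0$ we put $Q_{\Phi_w}=1$.

\begin{lem}
\label{X}
There is a polarized abelian scheme $X/\O_K$ of dimension $[F:\Q]$ with $\O_L$-action, such that $\cF_w=Q_{\Phi_w}\cH_w$ for all $w\in P$.
\end{lem}
\begin{proof}
By Honda--Tate theory \cite{Ta} the Weil number $\alpha$ belongs to a simple abelian variety over $\F_p$. Its endomorphism algebra is $\Q(\alpha)$, because $\alpha$ is not real and the local invariants over the prime field are integers. After an isogeny the maximal order acts. Tensoring with $\O_L$ gives an abelian variety $X_0/\F_p$ of dimension $[F:\Q]$, with a polarization in the usual sense that induces complex conjugation on $L$.

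At each prime dividing $p\fl\bar\fl$ the Dieudonn\'e or Tate module of $X_0$ is free of rank one over the completion of $\O_L$. So the polarization has a valuation at each of these primes, and by symmetry conjugate primes have the same valuation. All of them are split over $F$. Hence rescaling by a totally positive element of $F$ gives a polarization in our sense.

The group $X_0[w^\infty]$ is \'etale for $w\in P_0$. For $w\in P_1$ it has dimension $e/2$, so $\cF_w$ is the unique submodule of colength $e/2$ in $\cH_w\cong\F_p[\varpi]/\varpi^e$. Thus $\cF_w=Q_{\Phi_w}\cH_w$ holds for $X_0$. By Fact \ref{GM} the same formula defines a polarized formal lift, and this is algebraizable.
\end{proof}

\begin{defn}
A marked abelian scheme of rank $n$ over an $\O_K$-scheme is a polarized abelian scheme $A$ of dimension $n[F:\Q]$ with $\O_L$-action, such that $(\Lie A)_w=0$ for all $w\in P_0$, together with an $\O_L/N$-basis of the sheaf $\Hom_{\O_L}(X[N],A[N])$.
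\end{defn}

We call a prime $\fr$ of $L$ \'etale if $\fr\nmid p$ or $\fr\in P_0$. In particular $\fl$ is \'etale. For such $\fr$ and a marked $A$, the group $A[\fr^\infty]$ is \'etale, and we have local systems of rank $n$
$$\cT_\fr A=\Hom_{\O_L}(T_\fr X,T_\fr A),\qquad\cV_\fr A=\Q\otimes\cT_\fr A.$$
The algebra $\End^0_L(A)$ acts faithfully on each $\cV_\fr A$, with characteristic polynomials that lie in $L[T]$ and are independent of $\fr$.

\begin{lem}
\label{proper}
Marked abelian schemes of given rank, with polarizations of bounded degree, have a fine moduli space which is projective over $\O_K$.
\end{lem}
\begin{proof}
The moduli space is quasi-projective by the standard theory, so we check the valuative criterion. Inertia acts trivially on $A[N]$, hence $A$ has semistable reduction. The character group of the toric part is a projective $\O_L$-module. If it were non-zero, the Lie algebra of the torus would have a non-zero component at every $w|p$. This is excluded at $w\in P_0$. So the reduction is good, and the marking extends.
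\end{proof}

\subsection{Splitting models}
\label{splitting}
Fix $w_0\in P_1$ and write $\Phi=\Phi_{w_0}$. Let $D$ be a central simple $L$-algebra, split at $w_0$, with a positive involution $*$ of the second kind. Let $V_0$ be a left $D$-module with a totally positive definite hermitian form for which $*$ is the adjoint. Only two cases are needed:
\begin{itemize}
\item[(I)] $D=L$ and $V_0=L^2$ with the standard form,
\item[(II)] $D\neq L$ and $V_0=D$ with the reduced trace form.
\end{itemize}
The primes dividing $p\fl\bar\fl$ are split over $F$. So we can choose a $*$-stable $\O_L$-order $\O_D$ that is maximal at $w_0$, and an integral $\O_D$-lattice $\Lambda_0\subset V_0$ that is self-dual at these primes. Let $\epsilon$ be a primitive idempotent of $\O_{D,w_0}$, and let $d\geq2$ be the dimension of $\epsilon V_{0,w_0}$.

\begin{defn}
Let $\sigma\in\Phi$ and $\tau\notin\Phi$ be embeddings $L_{w_0}\to K$, and let $A$ be marked of rank $\dim_LV_0$. A $(\sigma,\tau)$-structure on $A$ consists of an action of $\O_D$, extending that of $\O_L$, on which the Rosati involution is $*$, and of a subbundle $\cG$ of $\cH'=\epsilon\cH_{w_0}$. With $\cF'=\epsilon\cF_{w_0}$ we require:
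\begin{itemize}
\item[(S.1)] $\cF_w=Q_{\Phi_w}\cH_w$ for all $w\in P-\{w_0\}$.
\item[(S.2)] $Q_\Phi\cH'\subset\cG\subset Q_{\Phi-\{\sigma\}}\cH'$, and $\cG/Q_\Phi\cH'$ has rank one.
\item[(S.3)] $Q_{\{\tau\}}\cG\subset\cF'\subset\cG$, and $\cG/\cF'$ has rank one.
\end{itemize}
\end{defn}

We fix the degree of the polarization to be that of $\Lambda_0\otimes_{\O_L}X$. The resulting moduli space is a splitting model in the sense of \cite{PR}, compare also \cite{BH}. Its smoothness is quickly verified.

\begin{lem}
\label{smooth}
The moduli space of $(\sigma,\tau)$-structures is smooth and projective over $\O_K$. Its special fibre, with the universal abelian scheme, does not depend on $(\sigma,\tau)$.
\end{lem}
\begin{proof}
Actions of $\O_D$ compatible with the Rosati involution are parametrized by a finite scheme, and the conditions on $\cG$ are closed in a Grassmannian. So projectivity follows from Lemma \ref{proper}. The last assertion holds because the reduction of $Q_\Psi$ depends only on $|\Psi|$.

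It is enough to prove smoothness along the special fibre. By Fact \ref{GM} and Morita equivalence we have to show that, for given $\cH'$, the pairs $(\cG,\cF')$ form a smooth scheme over the base $S$. The choice of $\cG$ is that of a line in the vector bundle $Q_{\Phi-\{\sigma\}}\cH'/Q_\Phi\cH'$ of rank $d$. The choice of $\cF'$ is then that of an invertible quotient of $\cG/Q_{\{\tau\}}\cG$. On both of these modules $\varpi$ acts as a scalar, so $\O_L$-stability is automatic.

It remains to see that $\cG/Q_{\{\tau\}}\cG$ is locally free of rank $d$. Locally write $\cH'=\O_S[T]^d/Q\O_S[T]^d$, where $T$ acts as $\varpi$ and $Q$ is the minimal polynomial of $\varpi$. The preimage $\tilde\cG\subset\O_S[T]^d$ of $\cG$ has a quotient that is finite and flat over $S$, so it is locally free of rank $d$ over $\O_S[T]$. It contains $Q_\Phi\O_S[T]^d$, and $Q_{\{\tau\}}Q_\Phi$ divides $Q$. Hence $\cG/Q_{\{\tau\}}\cG=\tilde\cG/(T-\tau(\varpi))\tilde\cG$, as required.
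\end{proof}

The special fibre has an $\F_p$-point $x$ with abelian variety $\Lambda_0\otimes X_{\F_p}$. Indeed $\cF'=\varpi^{e/2}\cH'$ there, so every $\cG$ as in (S.2) satisfies (S.3). By construction
\begin{equation}
\label{trivial}
\Frob_x\text{ acts trivially on }\cV_\fr A_x=V_0\otimes_LL_\fr.
\end{equation}
Let $Y$ be the connected component of the special fibre through $x$, and let $\cY_{\sigma,\tau}$ be the component of the moduli space which contains it. This is a smooth projective lift of $Y$, with geometrically connected fibres.

\begin{lem}
\label{mono}
Let $\fr\neq\bar\fr$ be an \'etale prime, and let $H_\fr$ be the group of $D$-linear automorphisms of $V_0\otimes_LL_\fr$ of reduced norm one. Then $H_\fr$ and the image of $\pi_1(Y)$ on $\cV_\fr A$ have a common open subgroup.
\end{lem}
\begin{proof}
Choose an embedding $K\to\C$. The local system is defined on all of $\cY_{\sigma,\tau}$, and the specialization map of geometric fundamental groups is surjective. Together with \eqref{trivial} this shows that the image in question is the closure of the monodromy group of $\cY_{\sigma,\tau}(\C)$.

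In characteristic $0$, conditions (S.2) and (S.3) say that $\sigma$ has multiplicity $d-1$ in $\cH'/\cF'$, that $\tau$ has multiplicity $1$, and that the other embeddings have multiplicity $d$ or $0$ according as they lie in $\Phi$ or not. The bundle $\cG$ is determined by $\cF'$. So $\cY_{\sigma,\tau}(\C)$ is a connected Shimura variety of PEL type. Its monodromy group is arithmetic in the unitary group of the $D$-module $H_1(A,\Q)$. This group has compact centre at infinity and is indefinite at two real places of $F$. The lemma follows from strong approximation for its derived group.
\end{proof}

\section{$A\boxtimes A'$ in Characteristic $0$}

Here we form tensor products of marked abelian schemes, with $X$ serving as the unit. Let $A$ be marked of rank $n$ over a $K$-scheme. Its support is the set of embeddings $L_w\to K$, $w\in P_1$, whose multiplicity in $\Lie A$ is somewhere different from $n$ times their multiplicity in $\Lie X$. An abelian scheme with a $(\sigma,\tau)$-structure has support $\{\sigma,\tau\}$.

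\begin{lem}
\label{tensor}
Let $A_1,\dots,A_m$ be marked abelian schemes with pairwise disjoint supports over a smooth $K$-scheme $S$ of finite type. Then there is a marked abelian scheme $B=A_1\boxtimes\dots\boxtimes A_m$ over $S$, whose support lies in the union of theirs, with isomorphisms
\begin{equation}
\label{iso}
\cT_\fr B\cong\cT_\fr A_1\otimes_{\O_L}\dots\otimes_{\O_L}\cT_\fr A_m.
\end{equation}
These respect the pairings defined by the polarizations, up to a scalar in $F^\times$. The construction is functorial in $L$-linear quasi-isogenies, and it is associative up to a rescaling of the polarization.
\end{lem}
\begin{proof}
We first work over $\C$. Put $T_i=\Hom_{\O_L}(H_1(X,\Z),H_1(A_i,\Z))$. Write the Riemann forms as traces of skew-hermitian forms $\Psi_X$ and $\Psi_i$, and define a hermitian form $h_i$ on $\Q\otimes T_i$ by $\Psi_i=\Psi_X\otimes h_i$. Consider the variation of Hodge structure
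$$H_1(X,\Z)\otimes_{\O_L}T_1\otimes_{\O_L}\dots\otimes_{\O_L}T_m$$
with the form $\Psi_X\otimes h_1\otimes\dots\otimes h_m$. At a real place of $F$ that does not lie below the support of $A_i$, the factor $T_i$ has type $(0,0)$ and $h_i$ is positive definite. So at each real place our structure is that of a single $H_1(A_i)$, tensored with a positive definite space of type $(0,0)$. It is therefore polarized and of type $\{(-1,0),(0,-1)\}$.

The form is perfect at the primes dividing $p\fl\bar\fl$. It becomes integral after multiplication by a totally positive element of $F$ which is a unit at these primes and depends only on $X$ and $m$. By \cite[4.4.3]{De1} we obtain a polarized abelian scheme $B$ over $S_\C$. It has the asserted support, it satisfies \eqref{iso}, and it is marked by the tensor product of the given bases.

The isomorphisms \eqref{iso} come from a Hodge class on a product of abelian varieties, and this property determines $B$ up to unique isomorphism. Such classes are absolute Hodge \cite[Theorem 2.11]{De3}. Hence the construction commutes with $\Aut(\C/K)$. So the morphism from $S_\C$ to the moduli space of Lemma \ref{proper} is defined over $K$, and so are the isomorphisms \eqref{iso}. The remaining assertions are visible on the lattices.
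\end{proof}

\section{$A\boxtimes A'$ in Characteristic $p$}

We do not need the tensor product to extend to a given integral model. It is enough to extend it after a modification, and to retain the Hecke operators at $\fl$.

\subsection{Extension after modification}

\begin{lem}
\label{extend}
Let $A_1,\dots,A_m$ be marked abelian schemes over a smooth projective $\O_K$-scheme $\cY$, with disjoint supports on $\cY_K$. Then there is a projective morphism $\cY'\to\cY$ from a normal flat $\O_K$-scheme, which is an isomorphism over $K$, such that $A_1\boxtimes\dots\boxtimes A_m$ extends to a marked abelian scheme over $\cY'$. For \'etale $\fr$ the isomorphism \eqref{iso} extends to $\cY'$.
\end{lem}
\begin{proof}
Take the normalization of the closure of the graph of the classifying morphism, whose target is projective by Lemma \ref{proper}. On a normal scheme, isomorphisms of local systems extend from dense open subsets.
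\end{proof}

\subsection{Hecke operators}
\label{hecke}
Fix a rank $n$, two polarization degrees, and two systems of multiplicities for the Lie algebra whose supports are disjoint. Let $S$ be the smooth projective $K$-scheme of pairs $(A,A')$ of marked abelian schemes with these invariants. The triple $(A,A',B=A\boxtimes A')$ embeds $S$ into the generic fibre of a product $\cN$ of three moduli spaces as in Lemma \ref{proper}. Let $\cS$ be the normalization of the closure of $S$ in $\cN$. It is projective over $\O_K$, and on it we have
$$\cT_\fl B\cong\cT_\fl A\otimes\cT_\fl A'.$$
Let $\cS_\infty\to\cS$ be the pro-\'etale $\GL_n(\O_E)^2$-torsor of trivializations $\eta:\O_E^n\cong\cT_\fl A$ and $\eta':\O_E^n\cong\cT_\fl A'$.

\begin{lem}
\label{action}
The action of $\GL_n(\O_E)^2$ on $\cS_\infty$ extends to a right action of $\GL_n(E)^2$. The pull-back of $B$ under $(g,g')$ is related to $B$ by an $L$-linear quasi-isogeny which respects the polarizations, is an isomorphism away from $\fl\bar\fl$, and has the matrix $g\otimes g'$ on $\cV_\fl$.
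\end{lem}
\begin{proof}
A marked abelian scheme may be modified along any lattice in its local system $\cV_\fl$. One replaces its \'etale $\fl$-divisible group by the one which belongs to the lattice, and its $\bar\fl$-divisible group by the Cartier dual of that. The result is marked, with a polarization of the same degree. This is valid for $\ell=p$ as well.

Modify $A$, $A'$ and $B$ along the lattices $\eta(g\O_E^n)$, $\eta'(g'\O_E^n)$ and their tensor product. We obtain a morphism $\cS_\infty\to\cN$. By Lemma \ref{tensor} it sends the generic fibre to $S$. As $\cS_\infty$ is normal and flat, the morphism factors through $\cS$. The trivializations $\eta g$ and $\eta'g'$ lift it to $\cS_\infty$. The group law can be checked on the generic fibre.
\end{proof}

\section{Endomorphisms}

In characteristic $p$ a tensor product has endomorphisms that do not lift. We first exhibit some of them, and then study the locus on which a given one exists.

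\subsection{Transpositions}
\label{transp}
We are in case (I) of subsection \ref{splitting}. Let $2\leq m\leq e/2$, and choose disjoint pairs $(\sigma_i,\tau_i)$ for $1\leq i\leq m$. Put $\cY=\prod_i\cY_{\sigma_i,\tau_i}$, with universal abelian schemes $A_1,\dots,A_m$. Its special fibre is $Y^m$. Let $\cY'\to\cY$ be any morphism with the properties in Lemma \ref{extend}, and let $B_0$ be the extension of $A_1\boxtimes\dots\boxtimes A_m$. If $y'$ is a geometric point of $\cY'$ over a point $y=(y_1,\dots,y_m)$ of $Y^m$, then
$$\cV_\fr B_{0,y'}=\cV_\fr A_{y_1}\otimes\dots\otimes\cV_\fr A_{y_m}.$$

\begin{prop}
\label{swap}
If $y_i=y_j$ with $i\neq j$, then there is an element of $\End_L^0(B_{0,y'})$ which interchanges the $i$th and the $j$th factor of $\cV_\fr B_{0,y'}$ for all \'etale primes $\fr\neq\bar\fr$.
\end{prop}
\begin{proof}
We first show that the assertion depends only on $y$. The fibre of $\cY'$ over $y$ is connected, by Zariski's connectedness theorem. On this fibre all the local systems $\cV_\fr B_0$ are constant. So on the normalization of each irreducible component the prime-to-$p$ Tate modules of $B_0$ are constant. By the Lang--N\'eron theorem the trace of $B_0$ over the function field of that component has full dimension, that is, $B_0$ is isogenous there to a constant abelian scheme. Consequently $\End^0_L(B_{0,y'})$, viewed inside the endomorphisms of the constant local systems, is the same at all points of a component. By connectedness it is the same on the whole fibre.

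Now let $\Delta\cong Y^{m-1}$ be the partial diagonal $y_i=y_j$. Let $\Delta'$ be an irreducible component of its preimage that maps onto $\Delta$. Endomorphisms specialize, so it suffices to treat the geometric generic point of $\Delta'$. Let $R$ be the algebra $\End^0_L(B_0)$ at this point. It is defined over a finitely generated extension of $\F_p(\Delta)$, whose Galois group has open image in $\pi_1(\Delta)$. By Lemma \ref{mono} the commutant of this Galois group on $\cV_\fr B_0$ is spanned by two projectors. They are the symmetrizer and the antisymmetrizer in the factors $i$ and $j$, of ranks $3\cdot2^{m-2}$ and $2^{m-2}$.

Take $\fr\nmid p$. By the theorem of Zarhin and Mori \cite[Chapitre XII, Th\'eor\`eme 2.5]{MB1}, which is Tate's conjecture on endomorphisms over finitely generated fields of characteristic $p$, this commutant is $R\otimes_LL_\fr$. So $R$ is a quadratic field extension of $L$, or else $R\cong L\times L$. In the first case $\cV_\fr B_0$ would be free over $R\otimes_LL_\fr$, and the two ranks would be equal. Hence $R$ contains an idempotent $u$ of rank $3\cdot2^{m-2}$. At every \'etale $\fr\neq\bar\fr$ it acts as a projector of that rank in the commutant, so it is the symmetrizer. The element $2u-1$ is the one we want.
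\end{proof}

\subsection{Casimir cycles}
\label{casimir}
We return to the scheme $\cS$ of subsection \ref{hecke}. Let $\fg\subset\End_E(E^n)$ be a semisimple Lie algebra over $E$. Let
$$\Omega\in\fg\otimes\fg\subset\End_E(E^n\otimes E^n)$$
be a non-zero multiple of the tensor dual to its Killing form. Let $G$ be the group of all $(g,g')\in\GL_n(E)^2$ such that $g\otimes g'$ commutes with $\Omega$, and put $G_0=G\cap\GL_n(\O_E)^2$. Since $\fg$ is the smallest subspace of $\End(E^n)$ with $\Omega\in\fg\otimes\End(E^n)$, conjugation by $g$ defines a homomorphism
$$\theta:G\to\Aut(\fg).$$
For nilpotent $u\in\fg$ the pair $(\exp u,\exp u)$ lies in $G$.

Let $Z_\infty$ be the scheme of pairs $(s,f)$, where $s$ is a point of the special fibre of $\cS_\infty$, and $f$ is a Rosati-symmetric $\O_L$-linear endomorphism of $B_s$ whose matrix on $\cV_\fl B_s$ is $\Omega$.

\begin{lem}
\label{cycle}
The group $G$ acts on $Z_\infty$. The action of $G_0$ makes $Z_\infty$ a pro-\'etale torsor over a projective $\F_p$-scheme $Z$.
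\end{lem}
\begin{proof}
Let $(g,g')\in G$. By Lemma \ref{action} the endomorphism $f$ induces a symmetric quasi-endomorphism of the modification of $B_s$, again with matrix $\Omega$. This is integral at $\fl$ because $\Omega$ is, at $\bar\fl$ by symmetry, and elsewhere because nothing has changed. So $G$ acts.

If $f$ is symmetric and has the characteristic polynomial of $\Omega$, then $\tr(ff^*)=\tr(f^2)$ has a fixed value. The scheme of all such $f$ is therefore finite over the special fibre of $\cS$. On this scheme $f$ is an endomorphism of the local system $\cV_\fl A\otimes\cV_\fl A'$, so the $\GL_n(\O_E)^2$-conjugacy class of its matrix is locally constant. Let $Z$ be the open and closed subscheme on which it is the class of $\Omega$. The trivializations in which the matrix equals $\Omega$ form a $G_0$-torsor over $Z$, and this is $Z_\infty$.
\end{proof}

\section{Proof of the Main Theorem}

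\subsection{Semisimplicity}
\label{necessity}
Let $\Gamma$ be an $\ell$-adic Lie quotient of $\Pi(C,x)$, with Lie algebra $\fg$. The geometric fundamental group of $C$ maps onto $\Gamma$. An open subgroup of $\Gamma$ defines a covering $C'\to C$ in which $x$ splits, so it is a quotient of some $\Pi(C',x')$. By class field theory all open subgroups have finite abelianization. Hence $\fg=[\fg,\fg]$. By Ado's theorem we may shrink $\Gamma$ and assume that it has a faithful representation $V$ over $\overline\Q_\ell$. It suffices to show that $V$ is semisimple, since $\fg$ is then reductive. Note that the irreducible constituents of $V$ have determinants of finite order.

Suppose that $\ell\neq p$. The constituents are pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{La}. A pure local system is geometrically semisimple \cite[Th\'eor\`eme 3.4.1]{De2}, so $V$ is semisimple.

Suppose that $\ell=p$. Representations of $\pi_1(C)$ are equivalent to unit-root convergent $F$-isocrystals \cite{Cr}, and these are overconvergent because $C$ is projective. The constituents are pure of weight $0$ by \cite[Theorem 4.2.2]{Ab}. The isocrystal underlying a pure $F$-isocrystal is semisimple \cite[Theorem 4.3.1]{AC}. So every subobject is the image of a horizontal projector. Such a projector is determined by its value at $x$, where Frobenius is the identity. Therefore it commutes with Frobenius, and $V$ is semisimple again.

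This proves one half of Theorem \ref{main}.

\subsection{Reductions}
For the other half we may assume $k=\F_p$, by base change. If $\fg_1$ and $\fg_2$ occur, then so does $\fg_1\oplus\fg_2$: apply Lemma \ref{curve} to the product of the two curves. So let $\fg$ be simple over $\Q_\ell$. It is then absolutely simple over a finite extension $E$ of $\Q_\ell$.

Suppose that $\fg$ is anisotropic. By Kneser's theorem it consists of the elements of trace zero in a central division algebra over $E$, see \cite{Ti}. Choose an admissible field $L$. Let $D$ be the division algebra over $L$ with that local invariant at $\fl$, the opposite one at $\bar\fl$, and no others. It has an involution of the second kind, which can be chosen positive. We are in case (II), and $\Lie H_\fl\cong\fg$. By \eqref{trivial} and Lemmas \ref{mono} and \ref{curve}, the algebra $\fg$ occurs.

From now on $\fg$ is isotropic, and we are in case (I).

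\subsection{Choice of Field}
Put $b=2\dim_E\fg$, and choose $K$ and an admissible $L$ with $e\geq4b$. Let $H=\SU(V_0)$, a group over $F$. By Lemma \ref{global} we can enlarge $L$, keeping $K$, so that we have:
\begin{itemize}
\item a Lie algebra $\fg_F$ over $F$ with totally negative definite Killing form $\kappa$ and with $\fg_F\otimes_FL_\fl\cong\fg$,
\item a non-trivial homomorphism $H/\{\pm1\}\to\Aut(\fg_F)$.
\end{itemize}
The space $\fg_L=\fg_F\otimes_FL$ carries the positive definite $H$-invariant hermitian form $-\kappa(u,\bar v)$. Since $-1$ acts trivially, it is an orthogonal sum $\bigoplus_j W_j\otimes\Sym^{2j}V_0$, with $2j\leq b$ and positive definite hermitian spaces $W_j$. Here $\Sym^{2j}V_0$ has the form induced by an $H$-equivariant embedding into $V_0^{\otimes b}$, which exists because $b$ is even. With $W=\bigoplus_jW_j$ we obtain an $H$-equivariant isometric embedding
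$$\fg_L\hookrightarrow V=W\otimes_LV_0^{\otimes b}.$$

Let $\fg_F$ act on $V$ by the adjoint representation on $\fg_L$ and by zero on its orthogonal complement. These operators are skew-hermitian. So the tensor $\Omega_0\in\End_L(V\otimes V)$ dual to $\kappa$ is self-adjoint. The group $\GL(V_0)$ normalizes $\fg_L\subset\End_L(V)$, and hence commutes with $\Omega_0$. By Schur--Weyl duality
\begin{equation}
\label{schur}
\Omega_0\text{ lies in the image of }\End_L(W\otimes W)\otimes_LL[S_{2b}],
\end{equation}
where the symmetric group permutes the $2b$ factors $V_0$.

\subsection{Choice of Shimura Variety}
Take $m=2b$ in subsection \ref{transp}. Choose an integral lattice $\Lambda_W\subset W$ that is self-dual at the primes dividing $p\fl\bar\fl$, and a basis of $\Lambda_W/N\Lambda_W$. Over $\cY_K$ we have the marked abelian schemes
$$A=\Lambda_W\otimes(A_1\boxtimes\dots\boxtimes A_b),\qquad A'=\Lambda_W\otimes(A_{b+1}\boxtimes\dots\boxtimes A_{2b})$$
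of rank $n=\dim_LV$. Their supports are disjoint. Let $\cS$ be the scheme of subsection \ref{hecke} with their invariants, so that we have a morphism $\cY_K\to\cS$. Choose $\cY'$ as in Lemma \ref{extend}. After replacing it by the normalized closure of a graph, we have a morphism $\cY'\to\cS$. The pull-back of $B$ is $\Lambda_W\otimes\Lambda_W\otimes B_0$, with the same Rosati involution, because this holds on the generic fibre and $\cY'$ is normal.

We identify $V\otimes_LL_\fl$ with $E^n$ by means of a basis of the completion of $\Lambda_W\otimes\Lambda_0^{\otimes b}$. In this way $\fg$ becomes a subalgebra of $\End_E(E^n)$.

\subsection{Choice of Point}
By Lemma \ref{curve} there are a curve $C_0/\F_p$, a point $x_0\in C_0(\F_p)$, and a morphism $C_0\to Y$ which sends $x_0$ to $x$ and preserves the monodromy group at $\fl$.

We lift the diagonal morphism $C_0\to Y^m$ to $\cY'$, without extending the function field. Let $R$ be the tensor product of $\O_K$ with a Cohen ring of $\F_p(C_0)$. This is a complete discrete valuation ring with residue field $\F_p(C_0)$. As $\cY$ is smooth, the generic point of $C_0$ lifts to $\cY(R)$. Since $\cY'\to\cY$ is proper and an isomorphism over $K$, we have $\cY'(R)=\cY(R)$. Reduction gives a rational map $C_0\to\cY'$ over the diagonal, and this is a morphism by properness.

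Apply Proposition \ref{swap} at the geometric generic point of $C_0$. It shows that the action of $\End_L(W\otimes W)\otimes L[S_{2b}]$ on the spaces $\cV_\fr B$, for \'etale $\fr\neq\bar\fr$, comes from quasi-endomorphisms of $B$. Under this action adjoints correspond to the Rosati involution, as one sees from the pairing between $\cV_\fr B$ and $\cV_{\bar\fr}B$ for some $\fr\nmid p$. By \eqref{schur} the tensor $\Omega_0$ is thus induced by a symmetric quasi-endomorphism. This is defined over $\F_p(C_0)$, because its realization is Galois invariant. So there is an integer $c>0$ such that $\Omega=c\Omega_0$ is induced by a symmetric endomorphism of $B$ over $C_0$.

We form the cycle $Z$ of subsection \ref{casimir} with this $\Omega$, and have constructed a morphism $C_0\to Z$. On the connected component that it meets, the torsor $Z_\infty$ and the map $\theta$ define a homomorphism
$$\rho:\pi_1(Z)\to\Aut(\fg).$$
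On $C_0$ both $\cV_\fl A$ and $\cV_\fl A'$ are obtained from the rank two local system of $Y$ through the representation $V$ of $\GL(V_0)$. By \eqref{trivial} and Lemma \ref{mono} we conclude:
\begin{itemize}
\item[(M.1)] $\rho(\Frob_{x_0})=1$.
\item[(M.2)] $\rho(\pi_1(C_0))$ is infinite.
\end{itemize}

\subsection{Choice of Curve}
Put $Z^0=Z_{red}$, and let $Z^{j+1}$ be the reduced singular locus of $Z^j$. The generic point of $C_0$ is sent into a connected component $U$ of one of the smooth schemes $Z^j-Z^{j+1}$. Let $\fm$ be the Lie algebra of $\rho(\pi_1(U))$. It is a $\Q_\ell$-subalgebra of $\Lie\Aut(\fg)=\fg$, and it is non-zero by (M.2).

The completion of $C_0$ at $x_0$ gives a point of $U(\F_p((t)))$. By (M.1) we can apply Lemma \ref{curve} to it, and we find that $\fm$ occurs over $\F_p$. In particular $\fm$ is semisimple, by subsection \ref{necessity}. It remains to prove that $\fm=\fg$.

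The map $Z_\infty\to Z$ induces isomorphisms of strictly henselian local rings. So the preimages of the $Z^j$ are the iterated singular loci of $Z_\infty$, and they are stable under $G$. Hence $G$ permutes the generic points of the preimage of $Z^j$. The subgroup $G_0$ has finitely many orbits on them, one for each irreducible component of $Z^j$. Let $\zeta$ be such a point over the generic point of $U$, and let $G_\zeta$ be its stabilizer in $G$. We obtain
\begin{equation}
\label{cocompact}
G=G_\zeta\gamma_1G_0\cup\dots\cup G_\zeta\gamma_rG_0
\end{equation}
for finitely many $\gamma_i\in G$. For a suitable base point, the image of $\pi_1(U)$ in $G_0$ is the decomposition group $G_\zeta\cap G_0$. This is open in $G_\zeta$, so $G_\zeta$ normalizes its Lie algebra. Therefore $\theta(G_\zeta)$ preserves $\fm$.

The Killing form of $\fg$ over $\Q_\ell$ is non-degenerate on the semisimple subalgebra $\fm$. Let $\pi\in\End_{\Q_\ell}(\fg)$ be the orthogonal projector onto $\fm$. It commutes with $\theta(G_\zeta)$. By \eqref{cocompact} the set of all $\theta(g)^{-1}\pi\theta(g)$, $g\in G$, is compact. Take $g=(\exp tu,\exp tu)$ with $u\in\fg$ nilpotent and $t\in\Q_\ell$. Then $\theta(g)^{-1}\pi\theta(g)$ is a bounded polynomial in $t$, so it is constant. This gives $[u,\fm]\subset\fm$. As $\fg$ is simple and isotropic, it is spanned by its nilpotent elements. So $\fm$ is a non-zero ideal, and $\fm=\fg$. Theorem \ref{main} is proved. \qed

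\medskip
In terms of towers the result reads as follows.

\begin{cor}
Let $k$ be any field of characteristic $p$, and let $\Gamma$ be an infinite compact $\ell$-adic Lie group with semisimple Lie algebra. Then every sufficiently small open subgroup of $\Gamma$ is the Galois group of a tower $\dots\to C_2\to C_1$ of \'etale coverings of curves over $k$, in which a point of $C_1(k)$ splits completely. If $k$ is finite, then $|C_i(k)|/g(C_i)$ is bounded below by a positive constant.
\end{cor}
\begin{proof}
Lie groups with the same Lie algebra have isomorphic open subgroups, and an open subgroup of a quotient of $\Pi(C,x)$ is a quotient of some $\Pi(C',x')$. This gives the tower over $\F_p$. Its curves are geometrically connected, so we can extend scalars to $k$. If $C_i$ has degree $d_i$ over $C_1$, then $|C_i(k)|\geq d_i$ and $g(C_i)-1=d_i(g(C_1)-1)$.
\end{proof}

\begin{appendix}

\section{Lemmas for finding number fields}

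The first lemma uses Robinson's device of perturbing Chebyshev polynomials \cite{Ro}.

\begin{lem}
\label{weil}
For all sufficiently large $s$ there is a CM field that is admissible for $(\Q_p(\mu_{p^s}),E)$.
\end{lem}
\begin{proof}
Choose a prime $c\notin\{p,\ell\}$, and let $r$ be a large power of $c$. Define the monic polynomial $D_r\in\Z[T]$ by $D_r(z+p/z)=z^r+(p/z)^r$. It is congruent to $T^r$ modulo $c$. It takes the values $\pm2p^{r/2}$ alternately at $r+1$ points of $[-2\sqrt p,2\sqrt p]$.

Fix $\nu$ so large that $z^2-az+p$ splits over $\Q_\ell$ whenever $a\equiv1+p\pmod{\ell^\nu}$. This is possible since the roots for $a=1+p$ are $1$ and $p$. We can add to $D_r$ a polynomial of degree at most three, with coefficients bounded independently of $r$, so that the sum $\Theta$ is Eisenstein at $c$ and satisfies
\begin{gather*}
\Theta(0)\equiv0,\quad\Theta'(0)\equiv1\pmod p,\\
\Theta(1+p)\equiv0,\quad\Theta'(1+p)\equiv1\pmod{\ell^\nu}.
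\end{gather*}
For $\ell=p$ the conditions are compatible, because $1+p$ is a unit. If $r$ is large, $\Theta$ still changes sign $r$ times, so all its roots lie in $(-2\sqrt p,2\sqrt p)$.

Let $F_1=\Q(a)$ with $\Theta(a)=0$, and let $\alpha$ be a root of $z^2-az+p$. Then $F_1$ is totally real, $F_1(\alpha)$ is a CM field, and $\alpha\bar\alpha=p$. By Hensel's lemma there is exactly one place $v_1|p$ of $F_1$ at which $a$ is not a unit, and its completion is $\Q_p$. The other places over $p$ exist because $r>1$, and they split in $F_1(\alpha)$. There is also a place $\lambda_1\neq v_1$ with completion $\Q_\ell$ that splits in $F_1(\alpha)$.

At $v_1$ the element $\alpha$ is a uniformizer of a ramified quadratic extension of $\Q_p$, and its norm is $p$. By local class field theory this extension lies in $K=\Q_p(\mu_{p^s})$ for large $s$. By weak approximation and Krasner's lemma there is a totally real finite extension $F/F_1$ in which all places over $v_1$ have completion $K$, and some place over $\lambda_1$ has completion $E$. Put $L=F(\alpha)$. Let $P_0$ consist of the primes over $p$ at which $\alpha$ is a unit, and let $P_1$ be a set of representatives for the pairs over $v_1$. Then (F.1) holds, and so does (F.2) for a suitable $\fl$ over $\lambda_1$.
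\end{proof}

\begin{lem}
\label{even}
An isotropic, absolutely simple, adjoint group $\mathbf G$ over $E$ contains a copy of $\PGL_2$.
\end{lem}
\begin{proof}
Suppose that the relative root system is reduced. By \cite[Th\'eor\`eme 7.2]{BT} a maximal split torus lies in a split semisimple subgroup with that root system. The relative roots generate the character group of the torus, so this subgroup is adjoint. Its principal three-dimensional subgroup is $\PGL_2$.

In the remaining cases the classification over local fields \cite{Ti} shows that $\mathbf G$ is the adjoint group of a hermitian or skew-hermitian form over a quadratic field or a quaternion algebra. The form is isotropic and has a non-zero anisotropic kernel. It therefore contains a subform $\langle c,c,-c\rangle$, and $\mathbf G$ contains $\SO(2,1)\cong\PGL_2$.
\end{proof}

\begin{lem}
\label{global}
Let $L$ be admissible for $(K,E)$, let $H=\SU(L^2)$, and let $\fg$ be an isotropic, absolutely simple Lie algebra over $E$. After replacing $L$ by a larger field that is admissible for $(K,E)$, there is a Lie algebra $\fg_F$ over $F$ with totally negative definite Killing form and $\fg_F\otimes_FL_\fl\cong\fg$, on which $\bar H=H/\{\pm1\}$ acts non-trivially.
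\end{lem}
\begin{proof}
Let $\lambda$ be the place of $F$ below $\fl$. It splits in $L$, so $\bar H$ becomes $\PGL_2$ over $F_\lambda=E$. By Lemma \ref{even} it acts non-trivially on $\fg$. Every nilpotent orbit has a rational point in the split form, so the geometric type of this action has a model over $\Q$ with the group $\PGL_2$. An inner twist gives a Lie algebra $\fg_1$ over $F$ with an $\bar H$-action of the same geometric type.

Let $J$ be the automorphism group of $\fg_1$ as an $\bar H$-module. It is a product of general linear groups. Let $M$ be the $J$-orbit of the Lie bracket of $\fg_1$, a smooth and geometrically connected variety over $F$. A point of $M$ over an extension field is a form of $\fg_1$ with its $\bar H$-action. Every such form arises from a point, by Hilbert's Theorem 90. Over a local field the isomorphism class of the form is locally constant.

Let $M_\lambda\subset M(F_\lambda)$ be the non-empty open set that gives $\fg$. For real $v$ let $M_v\subset M(F_v)$ be the open set of compact forms. It is non-empty, since the compact group $\bar H(F_v)$ preserves some compact form of the complexification. For $v$ below $P_1$ let $M_v=M(F_v)$. We now use the theorem of Moret-Bailly \cite{MB2}. It provides a finite extension $F'/F$ in which these finitely many places split completely, and a point of $M(F')$ that lies in the prescribed open set at every place above them. The field $LF'$ is admissible for $(K,E)$, and the point is the required Lie algebra.
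\end{proof}

\section{A lemma for finding curves}

The combination of Hilbert's irreducibility theorem with the Frattini subgroup is Serre's \cite[10.6]{Se}.

\begin{lem}
\label{curve}
Let $Z$ be a connected proper $\F_p$-scheme, and let $\rho$ be a continuous homomorphism from $\pi_1(Z)$ to an $\ell$-adic Lie group. Let $U\subset Z$ be a smooth, connected, locally closed subscheme, and let $y\in U(\F_p((t)))$ have the specialization $z\in Z(\F_p)$. Then there are a curve $C/\F_p$, a point $x\in C(\F_p)$ and a morphism $C\to Z$ sending $x$ to $z$, such that $\rho(\pi_1(C))=\rho(\pi_1(U))$. In particular, if $\rho(\Frob_z)=1$, this group is a quotient of $\Pi(C,x)$.
\end{lem}
\begin{proof}
Put $\Gamma=\rho(\pi_1(U))$. Its Frattini subgroup is open, and defines a connected finite \'etale Galois covering $U_1\to U$. Shrinking $U$ around $y$ does not change $\Gamma$, so we may assume that there is an \'etale map $h:U\to\A^r$.

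Choose $a_0\in\F_p(t)^r$ close to $h(y)$ and a large integer $\nu$. By Hilbert's irreducibility theorem for the ring $\F_p[t]$, see \cite[Chapter 13]{FJ}, there is a point $a\in a_0+t^\nu\F_p[t]^r$ whose fibre in $U_1$ is the spectrum of a field. Its fibre in $U$ is then the spectrum of a finite extension $k'$ of $\F_p(t)$. The absolute Galois group of $k'$ maps onto the Frattini quotient of $\Gamma$, and hence onto $\Gamma$.

As $a$ is close to $h(y)$, the inverse function theorem gives a point of $U(\F_p((t)))$ over $a$ that is close enough to $y$ to specialize to $z$. It defines an embedding $k'\to\F_p((t))$, that is, a place $x$ of $k'$ of degree one. Let $C$ be the curve with function field $k'$. The $k'$-point of $U$ extends to a morphism $C\to Z$ with the required properties.
\end{proof}

\end{appendix}

\end{document}
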